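\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Rem}{\operatorname{Rem}}

\numberwithin{equation}{section}

\begin{document}

\title[Damping in Thermal Equilibrium]{Damping of Fourier Modes for 1D NLW \\ in Thermal Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
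Consider the defocusing wave equation $-\partial_t^2u+\partial_x^2u=|u|^{p-1}u$, $p\geq 3$, on the whole line, with data drawn from its invariant Gibbs measure. For a linear equation, each Fourier mode of such a field oscillates forever. A nonlinearity is expected to damp these oscillations, but the rigorous results in this direction concern weak coupling limits.

We prove damping at fixed coupling and at every temperature. At each wave number $k\neq 0$, the time correlation of any two local observables tends to zero outside of a very thin set of times: within an interval of length $T$, it exceeds $\varepsilon$ on a set whose measure is at most a power of $\log T$. In particular, the dynamic structure factor has no atoms.

The field is a diffusion along null lines. We combine this with the Feynman--Kac formula and finite speed of propagation to bound the response of correlations to Lorentz boosts and dilations. The bound does not involve the growth of the linearized flow.
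\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Consider the 1D defocusing nonlinear wave equation (NLW)
\begin{equation}\label{NLW}
\left\{\begin{array}{l}
-\partial_t^2u+\partial_x^2u=V'(u),\qquad V(u)=\frac{1}{p+1}|u|^{p+1},\\
u:\R_t\times\R_x\to\R,
\end{array}\right.
\end{equation}
where $p\geq 3$ is a fixed real number. Formally, its Gibbs measure is
\[
d\mu(u,u_t)=\frac1Z\exp\left(-\int_\R \tfrac12|u_t|^2+\tfrac12|u_x|^2+V(u)\right)\text{``}d(u,u_t)\text{''}.
\]
We shall show that every Fourier mode of a $\mu$-distributed solution, with non-zero wave number, decorrelates from its initial value outside of a sparse set of times (cf., Theorem~\ref{main}).

The measure $\mu$ is defined through the Feynman--Kac formula. Let $\Omega>0$ be the normalized ground state of $-\frac12\partial_y^2+V(y)$, let $\lambda_0$ be its eigenvalue, and let $\gamma>0$ be the spectral gap. Put $a:=\Omega'/\Omega$. Under $\mu$, the position $u(0,\cdot)$ is the stationary solution of
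\begin{equation}\label{sde}
dy_x=a(y_x)\,dx+dB_x,
\end{equation}
whose one-point density is $\Omega^2$, and the velocity $u_t(0,\cdot)$ is an independent standard white noise.

\begin{thm}[McKean--Vaninsky, \cite{McV}]\label{MV}
For $\mu$-almost every initial datum, there is a unique continuous $u:\R^2\to\R$ which solves \eqref{NLW} in the sense of d'Alembert's formula. The law of $u$ is invariant under translations in space and in time.
\end{thm}

We write $\PP$ and $\E$ for this law and its expectation. It is also invariant under $t\mapsto -t$ and under $x\mapsto -x$.

\begin{defn}
A \textit{local observable} is a complex valued $F\in L^2(\PP)$ which depends only on the restriction of $u$ to some bounded set, called a \textit{support} of $F$. For local observables $F,G$, and for $t,k\in\R$, let
\begin{equation}\label{corr}
C_{F,G}(t,k):=\int_\R e^{-ikx}\Cov\Big(F(u),\,G\big(u(t+\cdot,x+\cdot)\big)\Big)\,dx.
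\end{equation}
Covariances and inner products are conjugate linear in the first slot.
\end{defn}

The integrand decays exponentially outside of the light cone (cf., Lemma~\ref{markov}). In the basic case $F=G=u(0,0)$, the quantity \eqref{corr} is the autocorrelation of the $k$-th Fourier mode:
\[
C_{F,F}(t,k)=\lim_{L\to\infty}\E\big[\overline{\hat u_L(0,k)}\,\hat u_L(t,k)\big],\qquad \hat u_L(t,k):=\frac1{\sqrt{L}}\int_0^Le^{-ikx}u(t,x)\,dx.
\]
For any $F$, the function $t\mapsto C_{F,F}(t,k)$ is the Fourier transform of a positive measure, known as the \textit{dynamic structure factor}.

It is helpful to compare with the Klein--Gordon equation, where $V(u)=\frac12u^2$. There the modes are independent harmonic oscillators, and for $F=u(0,0)$,
\begin{equation}\label{KG}
C_{F,F}(t,k)=\frac{\cos\big(t\sqrt{1+k^2}\big)}{1+k^2}.
\end{equation}
The structure factor consists of two atoms. Dispersion makes this flow mixing, but no individual mode decays. Decay of \eqref{corr} at a fixed $k$ is therefore not a consequence of mixing. It has to come from the nonlinearity.

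Our main result is the following.

\begin{thm}\label{main}
Let $p\geq3$, let $k\neq0$, and let $F,G$ be local observables.
\begin{enumerate}
\item For each $\varepsilon>0$, there is a constant $C$ such that, for every interval $J\subseteq\R$ of length $T\geq3$,
\[
\big|\{t\in J : |C_{F,G}(t,k)|>\varepsilon\}\big|\leq C(\log T)^C.
\]
\item There is a set $\mathcal E\subseteq[0,\infty)$, with $|\mathcal E\cap[0,T]|\leq T^{o(1)}$, such that
\[
\lim_{t\to\infty,\ t\notin\mathcal E}C_{F,G}(t,k)=0.
\]
\item The dynamic structure factor of $F$ at $k$ has no atoms.
\end{enumerate}
For $k=0$, assertions (1) and (2) hold after subtracting a constant from $C_{F,G}(\cdot,0)$, and the only possible atom is at frequency zero.
\end{thm}

\begin{rem}
Rescaling space, time and amplitude reduces any positive temperature and coupling constant to the normalization above. We do not prove that the exceptional set is bounded, and we obtain no rate of decay. Our proof uses the homogeneity of $V$, and so it does not allow a mass term. Whether the constant at $k=0$ vanishes is a question about conserved quantities, which we do not address.
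\end{rem}

\subsection{General Background}

An invariant measure for the cubic NLW on the circle was found by Friedlander in \cite{Fri}. McKean and Vaninsky treated general restoring forces, as well as infinite volume, in \cite{McV}. Much less is known about the long time behavior of such flows. McKean studied ergodicity for sinh-Gordon in \cite{McK}. Recently, Zhang and Liu \cite{ZL} proved that the white noise KdV flow of Killip, Murphy, and Vi\c san \cite{KMV} is mixing. Both \cite{McK} and \cite{ZL} rely on complete integrability.

The damping of modes by collisions is a basic prediction of phonon physics and of wave turbulence. The closest rigorous result is that of Lukkarinen and Spohn in \cite{LS}. They considered the lattice NLS in dimensions $d\geq4$, with Gibbs data and coupling $\lambda$. They proved exponential damping in the limit $\lambda\to0$, for times up to a small multiple of $\lambda^{-2}$, and they described such decay at fixed coupling as out of reach for every nonlinear wave equation. Theorem~\ref{main} gives a weaker form of decay, but at fixed coupling and on an infinite time interval. We know of no earlier result of this kind for a wave equation. In one dimension, even the perturbative damping rate of the $\varphi^4$ field is infrared divergent (cf., \cite{SSV}).

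There are also structural results in quantum statistical mechanics. In \cite{NRT}, Narnhofer, Requardt, and Thirring showed that quasi-particles with a sharp dispersion law at positive temperature cannot scatter. In \cite{AD}, Ampelogiannis and Doyon proved ergodicity of spin lattices along almost every ray, and studied the undamped modes at each frequency and wave number through Hilbert spaces of the kind used below. Their results include free systems, and so do not exclude such modes.

The idea of extracting time decay from a symmetry which moves the equilibrium state goes back to Narnhofer and Thirring \cite{NT} for Galilei boosts. For Lorentz boosts, it was used by J\"akel, Narnhofer, and Wreszinski \cite{JNW}. In our setting there is an obstacle. Boosts and dilations change the quadratic variation of $u$, so the transformed law is singular with respect to $\PP$, even on bounded sets. A frequency cut-off removes the singularity, but the linearized flow may amplify the resulting error exponentially in time. We shall instead integrate by parts along null segments.

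Several of our tools are borrowed. Brownian data on null lines appear in the work of Brze\'zniak and Jendrej \cite{BJ} on wave maps. We use martingale differences as in Gordin \cite{Gor}, a pair of forward and backward martingales as in Lyons--Zheng \cite{LZ}, and the vertical derivative of Dupire \cite{Dup}.

\subsection{Reformulation of Theorem~\ref{main}}\label{reform}

We pass to null coordinates and to a Hilbert space attached to the wave number $k$. There, Theorem~\ref{main} splits into three parts: Theorem~\ref{ward}, proven in Section~\ref{secward}, and Theorems~\ref{light} and~\ref{sparse}, proven in Section~\ref{secdecay}.

From now on, a point is written $z=(s,r)$, where $t=s+r$ and $x=s-r$. Equation \eqref{NLW} becomes $\Box u:=\partial_s\partial_ru=-V'(u)$, that is,
\begin{equation}\label{rect}
u(s_2,r_2)-u(s_1,r_2)-u(s_2,r_1)+u(s_1,r_1)=-\int_{s_1}^{s_2}\!\int_{r_1}^{r_2}V'(u)\,dr\,ds.
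\end{equation}
Let $U_zF(u):=F(u(z+\cdot))$. Thus $\tau_t:=U_{(t/2,t/2)}$ is time translation and, with $\mathbf e:=(1,-1)$, the operator $U_{\mathbf e}$ translates space by two units.

Write $z\preceq z'$ if $s\leq s'$ and $r\geq r'$; this means that $z$ lies to the left of $z'$, at a space-like or null separation. Define
\[
\cF_z:=\sigma\big(u(w):w\preceq z\big),\qquad \cG_z:=\sigma\big(u(w):w\succeq z\big),\qquad P_z:=\E[\,\cdot\mid\cF_z].
\]
Let $\Pi:=P_{\mathbf e}-P_0$, and let $\cK\subseteq L^2(\PP)$ be the range of this projection. For a local observable $F$ of mean zero, put
\[
\hat F(\kappa):=\sum_{n\in\Z}e^{-i\kappa n}\,\Pi U_{n\mathbf e}F\in\cK.
\]

\begin{prop}\label{fourier}
Let $F,G$ be local observables of mean zero.
\begin{enumerate}
\item The function $\hat F$ is smooth, and $\|\hat F(\kappa)\|\lesssim\|F\|_2$, with a constant depending only on a support of $F$. Moreover,
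\begin{equation}\label{parseval}
\langle\hat F(\kappa),\hat G(\kappa)\rangle=\sum_{n\in\Z}e^{-i\kappa n}\,\E\big[\bar F\,U_{n\mathbf e}G\big].
\end{equation}
\item We have $\widehat{U_zF}(\kappa)=\hat U_z(\kappa)\hat F(\kappa)$, where
\begin{equation}\label{Uhat}
\hat U_z(\kappa):=\sum_{n\in\Z}e^{-i\kappa n}\,\Pi U_{z+n\mathbf e}\Pi.
\end{equation}
For each $\kappa$, this is a strongly continuous unitary representation of $\R^2$ on $\cK$, and $\|\partial_\kappa\hat U_z(\kappa)\|\leq|s|+|r|+1$.
\end{enumerate}
\end{prop}

We prove this in Section~\ref{secnull}. We now fix $k$ and put $\kappa:=2k$. A hat without an argument is evaluated at this $\kappa$.

\begin{defn}
A \textit{product} is an observable of the form
\begin{equation}\label{product}
\Phi=\prod_{j=1}^N\varphi_j(u(z_j)),\qquad \varphi_j\in C_c^\infty(\R).
\end{equation}
We write $\Phi^\circ:=\Phi-\E\Phi$. Let $\cO$ be the linear span of the observables
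\[
\int_{\R^{2N}}w(z_1,\ldots,z_N)\,\Phi^\circ\,dz_1\cdots dz_N,\qquad w\in C_c^\infty(\R^{2N}).
\]
\end{defn}

Elements of $\cO$ are bounded and have mean zero. The class $\cO$ is preserved by $U_z$ and by its generators, which we denote $\partial_s$ and $\partial_r$. Every local observable of mean zero is an $L^2$ limit of elements of $\cO$ with a common support. We use the same symbols for the generators of $\hat U_z$, so that $\Box\hat F=\widehat{\Box F}$ for $F\in\cO$.

Let $z_{t,n}:=(\frac t2+n,\frac t2-n)$. For $F,G\in\cO$, we apply the vector fields $s\partial_s$ and $r\partial_r$ to the correlation function and take the Fourier transform:
\begin{align*}
\sS_t(F,G)&:=\sum_{n}e^{-i\kappa n}\big(\tfrac t2+n\big)\,\E\big[\bar F\,U_{z_{t,n}}\partial_sG\big],\\
\sR_t(F,G)&:=\sum_{n}e^{-i\kappa n}\big(\tfrac t2-n\big)\,\E\big[\bar F\,U_{z_{t,n}}\partial_rG\big].
\end{align*}
These are $O(1+|t|)$, by Proposition~\ref{fourier}. For a finitely supported complex measure $h$ on $\R$, let $G_h:=\int\tau_tG\,dh(t)$. Our main estimate improves on the linear bound whenever $\hat G_h$ is small.

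\begin{thm}\label{ward}
Let $F,G\in\cO$ and let $A,T\geq1$. Let $h$ be a finitely supported measure on $[-T,T]$ with total variation at most $2$. Then
\[
\left|\int\sS_t(F,G)\,dh\right|+\left|\int\sR_t(F,G)\,dh\right|\leq C_FT\Big(A\|\hat G_h\|+A^{-1}\|\hat G\|\Big)+C_{F,G}A\sqrt T.
\]
Neither constant depends on $A$, $T$, or $h$, and $C_F$ does not depend on $G$.
\end{thm}

The space $\cK$ carries all of the wave numbers in $k+\pi\Z$. Since $\hat U_{\mathbf e}=e^{2ik}$, the operator
\[
Q:=\frac12\int_0^2e^{-ikx}\,\hat U_{x\mathbf e/2}\,dx
\]
is the orthogonal projection onto the vectors on which spatial translation by $x$ acts as $e^{ikx}$. By \eqref{parseval}, for $F,G$ of mean zero,
\begin{equation}\label{Cform}
C_{F,G}(t,k)=2\langle Q\hat F,\hat\tau_tQ\hat G\rangle.
\end{equation}
Let $\cH$ be the closure of $\{Q\hat G:G\in\cO\}$. Note that $Q\hat G$ is itself the transform of an element of $\cO$, and that $\Box=\partial_t^2+k^2$ on $\cH$.

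\begin{thm}\label{light}
Let $k\neq0$. If $\psi\in\cH$ obeys $\hat\tau_t\psi=e^{i\omega t}\psi$ for all $t$, where $\omega=\pm k$, then $\psi=0$.
\end{thm}

\begin{thm}\label{sparse}
Let $F,G\in\cO$ and let $\varepsilon>0$. There is a constant $C$ such that, for every interval $J$ of length $T\geq3$,
\[
\big|\{t\in J:|\langle\Box\hat F,\hat\tau_t\hat G\rangle|>\varepsilon\}\big|\leq C(\log T)^C.
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $F$ and $G$ have mean zero. Suppose that $\psi\in\cH$ is orthogonal to $\Box Q\hat H$ for all $H\in\cO$. Then $f(t):=\langle\psi,\hat\tau_tQ\hat H\rangle$ solves $f''+k^2f=0$, and so the spectral measure of $\psi$ is carried by $\{\pm k\}$. If $k\neq0$, then Theorem~\ref{light} gives $\psi=0$. Hence the vectors $\Box Q\hat H$ are dense in $\cH$.

By \eqref{Cform}, the function $C_{F,G}(\cdot,k)$ is therefore a uniform limit of functions to which Theorem~\ref{sparse} applies. This gives (1). For $k=0$, we first remove from $Q\hat F$ its projection onto the $\hat\tau_t$-invariant vectors, which contributes a constant to \eqref{Cform}.

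For (2), choose $T_j\uparrow\infty$ such that the bound in (1), with $\varepsilon=1/j$, is at most $T^{1/j}$ for $T\geq T_j$. Then let $\mathcal E$ be the union of the sets $\{T_j\leq t<T_{j+1}:|C_{F,G}(t,k)|>1/j\}$. Finally, (3) follows from (1) and Wiener's theorem.
\end{proof}

\section{The field along null lines}\label{secnull}

In this section, we describe the law of $u$ on null segments and prove Proposition~\ref{fourier}. The properties of the drift $a$ that we need are collected in Appendix~\ref{appground}.

\subsection{The Markov Property}

A \textit{staircase} is a polygonal curve $x\mapsto\Gamma(x)$ whose velocity on each edge is either $(1,0)$ or $(0,-1)$. We call these $s$-edges and $r$-edges, respectively. A staircase is increasing with respect to $\preceq$, and its parameter is the spatial coordinate, up to a constant.

\begin{lem}\label{markov}
\begin{enumerate}
\item Given $u(z)$, the $\sigma$-algebras $\cF_z$ and $\cG_z$ are independent.
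\item Let $\Gamma$ be a staircase. Then $y_x:=u(\Gamma(x))$ solves \eqref{sde}, where $B$ is a Brownian motion for the filtration $\cF_{\Gamma(x)}$. For $x<x'$, the $\sigma$-algebra $\cF_{\Gamma(x')}$ is generated by $\cF_{\Gamma(x)}$ and the increments of $B$ on $[x,x']$.
\item Let $z\preceq z'$ have spatial coordinates $x,x'$. If $G\in L^2(\cG_{z'})$ has mean zero, then $\|P_zG\|_2\leq e^{-\gamma(x'-x)}\|G\|_2$.
\end{enumerate}
\end{lem}

\begin{proof}
By finite speed of propagation, $\cF_z$ is generated by the Cauchy data at the time of $z$ on the half-line to the left of $z$. Likewise, $\cG_z$ is generated by the data on the right. These data have law $\mu$, which gives (1).

Let $z$ have Cartesian coordinates $(t,x)$, and let $z'$ have Cartesian coordinates $(t\pm\sigma,x+\sigma)$, with $0<\sigma\leq1$. In these coordinates, d'Alembert's formula gives
\begin{align*}
u(z')-u(z)&=\frac{u(t,x+2\sigma)-u(t,x)}2\pm\frac12\int_x^{x+2\sigma}u_t(t,x')\,dx'+O(\sigma^2)\\
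&=\sigma a(u(z))+\xi+O(\sigma^{3/2}).
\end{align*}
Here $\xi\sim\mathcal N(0,\sigma)$ is independent of $\cF_z$, and the errors are measured in any $L^q(\PP)$, $q<\infty$. Joining two points by two null segments, we obtain
\begin{equation}\label{holder}
\|u(w)-u(w')\|_q\lesssim_q|w-w'|^{1/2}.
\end{equation}
Let $B_x:=y_x-y_{x_0}-\int_{x_0}^xa(y)$. Summing the expansion over fine partitions, we see that $B_x$ and $B_x^2-x$ are martingales. By L\'evy's theorem, $B$ is a Brownian motion.

If $z\preceq z'$ lie on one edge, then $\{w\preceq z'\}\setminus\{w\preceq z\}$ is a half-strip. By \eqref{rect} and Gronwall's inequality, $u$ is determined there by its values on that edge and on the ray bordering $\{w\preceq z\}$. As \eqref{sde} has unique strong solutions, (2) follows.

For (3), note that $P_{z'}G=\E[G\mid u(z')]$ by (1). Now join $z$ to $z'$ by a staircase, and use (2) and the spectral gap.
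\end{proof}

We record two consequences. First, for a fixed staircase $\Gamma$ and for $Y\in L^2(\PP)$, the martingale representation theorem gives an adapted process $b_x(Y)$ such that
\begin{equation}\label{ito}
d\big(P_{\Gamma(x)}Y\big)=b_x(Y)\,dB_x,\qquad\int\E|b_x(Y)|^2\,dx\leq\|Y\|_2^2.
\end{equation}
Second, let $F$ be a bounded local observable of mean zero, and let $|c_n|\leq1$. The usual fourth moment bound for exponentially mixing sequences gives
\begin{equation}\label{fourth}
\Big\|\sum_{|n|\leq L}c_nU_{n\mathbf e}F\Big\|_4\lesssim\sqrt L,\qquad L\geq1,
\end{equation}
with a constant depending only on $\|F\|_\infty$ and on the diameter of a support.

Next, we integrate by parts on a null segment. For a function $g$ on $C([0,K])$, let $Dg(X):=\frac{d}{dc}\big|_{c=0}g(X+c)$ be its derivative along the constant functions.

\begin{lem}\label{ibp}
Let $K\geq1$, let $X_\rho:=u(z+(0,\rho))$ for $0\leq\rho\leq K$, and let
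\[
m(X):=a(X_0)+a(X_K)-\int_0^KV'(X_\rho)\,d\rho.
\]
Suppose that $g$ is continuously differentiable along constants, and that $g$ and $Dg$ grow at most polynomially in $\|X\|_\infty$. Then $\E[Dg(X)]=-\E[m(X)g(X)]$. Moreover, $\|m(X)\|_4\lesssim\sqrt K$.
\end{lem}

\begin{proof}
By Lemma~\ref{markov} and reversibility, $X$ is a stationary solution of \eqref{sde}. By the Feynman--Kac formula, its law has density
\[
\Omega(X_0)\Omega(X_K)\exp\left(-\int_0^K\big(V(X_\rho)-\lambda_0\big)\,d\rho\right)
\]
with respect to Wiener measure with a Lebesgue distributed starting point. The latter measure is invariant under adding constants, and $m$ is the logarithmic derivative of the density. This proves the identity. By It\^o's formula and \eqref{riccati}, we have $m(X)=2a(X_0)+\int_0^Ka'(X_\rho)\,dW_\rho$ for a Brownian motion $W$. The bound follows from the Burkholder--Davis--Gundy inequality.
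\end{proof}

\subsection{Proof of Proposition~\ref{fourier}}

We have $U_zP_wU_{-z}=P_{w+z}$. The terms $\Pi U_{n\mathbf e}F$ vanish for large negative $n$, and decay exponentially as $n\to+\infty$ by Lemma~\ref{markov}. The same lemma shows that the mutually orthogonal spaces $U_{n\mathbf e}\cK$ span the functions of mean zero. Thus $F\mapsto\hat F$ extends to a unitary map from these functions onto $L^2([-\pi,\pi],\frac{d\kappa}{2\pi};\cK)$, which turns $U_{\mathbf e}$ into multiplication by $e^{i\kappa}$. This gives (1).

Since $U_z$ commutes with $U_{\mathbf e}$, it acts as multiplication by \eqref{Uhat}. If $w\succeq\mathbf e$, then $U_w\cK$ is orthogonal to $L^2(\cF_{\mathbf e})$. If $w\preceq-\mathbf e$, then $U_w\cK\subseteq L^2(\cF_0)$. In both cases $\Pi U_w\Pi=0$, and so \eqref{Uhat} is a trigonometric polynomial of degree at most $|s|+|r|+1$. Unitarity and the group law hold for almost every $\kappa$, hence for every $\kappa$. Strong continuity is inherited from $U_z$, and the derivative bound is Bernstein's inequality. \qed

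\section{Response to boosts and dilations}\label{secward}

In this section, we prove Theorem~\ref{ward}. For $\theta\in\R$, let
\begin{equation}\label{scaling}
u^\theta(s,r):=e^{-\theta}u\big(e^{-(p+1)\theta}s,\,e^{2\theta}r\big).
\end{equation}
This is again a stationary solution of \eqref{NLW}. We have combined a dilation with the boost for which the quadratic variation in $r$ is unchanged. For an observable $\Phi$, we study the response
\[
\delta(\Phi):=\frac{d}{d\theta}\Big|_{\theta=0}\E\,\Phi(u^\theta).
\]

\subsection{A Response Formula}

Let $1\leq T\leq L$. Fix a bi-infinite staircase $\Gamma$ with edges of unit length, which lies in $\{-4T\leq t\leq-3T\}$ and is parametrized by the spatial coordinate. Let $\tilde\Gamma(x):=\Gamma(x)+(0,7T)$, which lies in $\{3T\leq t\leq4T\}$. Write $s(x)$ for the common $s$-coordinate of $\Gamma(x)$ and $\tilde\Gamma(x)$. Let $\Sigma$ be the set of parameters of the $s$-edges, and put
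\[
d\varrho(x):=\tfrac{p+3}2\,1_\Sigma(x)\,dx.
\]

Let $b_x(Y)$ be as in \eqref{ito}. The law of $u$ is invariant under $z\mapsto-z$, which exchanges left and right. Hence the backward martingale $\E[Y\mid\cG_{\tilde\Gamma(x)}]$ has an integrand $\tilde b_x(Y)$ of the same kind, and $\int\E|\tilde b_x(Y)|^2\,dx\leq\|Y\|_2^2$.

For a product $\Phi$ as in \eqref{product}, let $\Phi_x^-$ be the product of the factors with $s_j\leq s(x)$, and let $\Phi_x^+$ be the product of the others.

\begin{prop}\label{response}
There is a random variable $I=I_{T,L}$, with $\E I=0$ and $\|I\|_4\lesssim\sqrt{TL}$, such that
\begin{equation}\label{respformula}
\delta(\Phi)=\E[\Phi I]+\int\E\big[\tilde b_x(\Phi_x^-)\,b_x(\Phi_x^+)\big]\,d\varrho(x)
\end{equation}
for every product $\Phi$ whose points lie in $\{|t|\leq2T,\ |x|\leq9L\}$.
\end{prop}

\begin{proof}
Let $[x_0,x_1]:=[-15L,15L]$, so that $\Gamma(x_0)\preceq z_j\preceq\Gamma(x_1)$ for all $j$. Let $y,B$ be as in Lemma~\ref{markov}, and let $y_x^\theta:=u^\theta(\Gamma(x))$. Put $\zeta_x:=-(p+1)$ on $s$-edges and $\zeta_x:=2$ on $r$-edges. The rescaling in \eqref{scaling} maps $\Gamma$ to another staircase. Hence, by Lemma~\ref{markov}, $y^\theta$ is a diffusion with one-point density $e^\theta\Omega(e^\theta y)^2$ and with generator
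\begin{equation}\label{generator}
e^{\zeta_x\theta}\Big(\tfrac12e^{-2\theta}\partial_y^2+e^{-\theta}a(e^\theta y)\partial_y\Big).
\end{equation}
Let $X^x$ be the restriction of $u$ to the null segment from $\Gamma(x)$ to $\tilde\Gamma(x)$. It is measurable with respect to both $\cF_{\Gamma(x)}$ and $\cG_{\tilde\Gamma(x)}$. With $c_x:=(\zeta_x-1)a(y_x)+y_xa'(y_x)$, we define
\begin{equation}\label{Idef}
I:=1+2y_{x_0}a(y_{x_0})+\int_{x_0}^{x_1}\Big(c_x+\tfrac{p+3}2\,1_\Sigma(x)\,m(X^x)\Big)\,dB_x.
\end{equation}
Then $\E I=0$, and $\|I\|_4\lesssim\sqrt{TL}$ by Lemma~\ref{ibp}.

It remains to prove the identity \eqref{respformula}. Constants may now depend on $T$, $L$, and the $\varphi_j$. We write $M_n$ for any quantity of the form $C\exp(Cn^{(p-1)/2})$, and $\epsilon_n$ for any quantity of the form $C\exp(-cn^{(p+3)/2})$. Note that $\sum_nM_n\epsilon_n<\infty$.

\smallskip
\textbf{Step 1}, truncation. Let $f_n$ be $V'$ multiplied by a smooth cut-off at scale $n$, equal to $1$ on $[-n,n]$. Then $f_n\in C_c^3(\R)$ and $\|f_n'\|_\infty\lesssim n^{p-1}$. Given locally bounded data on a staircase, write them as $\alpha(s)+\beta(r)$, where $\alpha$ collects the increments on $s$-edges and $\beta$ those on $r$-edges. Let $u_n$ solve
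\begin{equation}\label{truncated}
u_n(s,r)=\alpha(s)+\beta(r)-\iint_{\Delta(s,r)}f_n(u_n),
\end{equation}
where $\Delta(s,r)$ is the part of the light cone of $(s,r)$ between this point and the staircase. On a bounded domain of dependence, \eqref{truncated} is a contraction in the supremum norm with weight $e^{-\lambda t}$ above the staircase, and $e^{\lambda t}$ below it, where $\lambda=2\|f_n'\|_\infty^{1/2}$. Therefore $\Psi_n:=\Phi(u_n)$, regarded as a function of the data on $\Gamma|_{[x_0,x_1]}$, has three Fr\'echet derivatives bounded by $M_n$.

Let $Z$ be the finite set consisting of $x_0$, $x_1$, the corners of $\Gamma|_{[x_0,x_1]}$, and the parameters at which a characteristic through some $z_j$ crosses an edge transversally. Changing the data on an interval that avoids $Z$ changes $\alpha+\beta$ only on a strip which misses the points $z_j$. Thus $\Psi_n$ also obeys the hypothesis \eqref{thin} of Lemma~\ref{vega}.

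We claim that, for every compact $\mathcal Q\subseteq\R^2$,
\begin{equation}\label{tail}
\PP\big(\sup\nolimits_{\mathcal Q}|u|>n\big)\leq\epsilon_n.
\end{equation}
Indeed, by \eqref{holder} and Kolmogorov's criterion, the $C^{1/4}$ norm of $u$ on a compact set is integrable. Using a grid of mesh $\sigma$ and Lemma~\ref{ground}, the probability is at most $C\sigma^{1/4}+\sigma^{-2}\epsilon_n$. We then optimize in $\sigma$.

Let $q(\theta):=\E\Phi(u^\theta)$ and $q_n(\theta):=\E\Psi_n(y^\theta)$, for $|\theta|\leq1$. By \eqref{tail} and uniqueness, $|q_n-q|\leq\epsilon_n$. By Lemma~\ref{vega}, $|q_n''|\leq M_n$. We apply the inequality $\|g'\|_\infty^2\lesssim\|g\|_\infty(\|g\|_\infty+\|g''\|_\infty)$ to $g=q_{n+1}-q_n$. It follows that $q\in C^1$, with bounds uniform in the points $z_j$, and that $\delta(\Phi)=\lim q_n'(0)$. In the notation of Lemma~\ref{vega},
\begin{equation}\label{qn}
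q_n'(0)=\E\big[\Psi_n\big(1+2y_{x_0}a(y_{x_0})\big)\big]+\int_{x_0}^{x_1}\E[c_x\nabla_x\Psi_n]\,dx-\int_{x_0}^{x_1}\E[\nabla_x^2\Psi_n]\,d\varrho(x),
\end{equation}
and $\nabla_x\Psi_n=b_x(\Psi_n)$.

\smallskip
\textbf{Step 2}, the second derivative. Fix $x\in\Sigma\cap[x_0,x_1]\setminus Z$. Write $X=X^x$, and factor $\Psi_n=\Psi_n^-\Psi_n^+$ as we did $\Phi$. As the points $z_j$ lie between the two staircases, those of $\Phi_x^-$ obey $z_j\preceq\Gamma(x)$, and those of $\Phi_x^+$ obey $z_j\succeq\tilde\Gamma(x)$.

Consider the staircase which runs from $\tilde\Gamma(x)$ to $\Gamma(x)$ and then follows $\Gamma$. Its domain of dependence contains the points of $\Phi_x^+$. Prescribe a path $X'$ on its first edge, and continue it by \eqref{sde} along $\Gamma$. Let $g_n(X')$ be the expectation of $\Phi_x^+$, evaluated on the solution of \eqref{truncated} with these data. The functions $Dg_n$ and $D^2g_n$ are bounded by $M_n$ times a polynomial in $|X_0'|$.

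Let $X^n$ be the restriction to this first edge of the truncated solution with data $y$ on $\Gamma$. A jump of size $c$ in the data at $x$ adds $c$ to $\alpha$ from $s(x)$ onwards. It therefore replaces $X^n$ by $X^n+c$, and does not affect $\Psi_n^-$. Hence
\[
\nabla_x^2\Psi_n=\Psi_n^-D^2g_n(X^n),\qquad b_x(\Psi_n)=\Psi_n^-Dg_n(X^n),\qquad b_x(\Psi_n^+)=Dg_n(X^n).
\]
By \eqref{tail}, we have $X^n=X$ and $\Psi_n^-=\Phi_x^-$ off an event of probability $\epsilon_n$.

Now perform the same construction after the reflection $z\mapsto-z$. Let $\tilde\Psi_n^-$ be $\Phi_x^-$ evaluated on the truncated solution with data $u|_{\tilde\Gamma}$. We obtain a function $\tilde g_n$, with analogous bounds, such that
\[
\big\|\tilde g_n(X)-\E[\Phi_x^-\mid\cG_{\tilde\Gamma(x)}]\big\|_2\leq\epsilon_n,
\]
and such that $D\tilde g_n(X)=\tilde b_x(\tilde\Psi_n^-)$ off an event of probability $\epsilon_n$.

Since $X$ is $\cG_{\tilde\Gamma(x)}$-measurable, we may exchange $\Psi_n^-$ and $\tilde g_n(X)$ when they are integrated against a function of $X$. With errors $O(M_n\epsilon_n)$, Lemma~\ref{ibp} then gives, for almost every such $x$,
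\begin{align*}
-\E[\nabla_x^2\Psi_n]&\approx-\E\big[\tilde g_n(X)D^2g_n(X)\big]\\
&=\E\big[D\tilde g_n(X)Dg_n(X)\big]+\E\big[m(X)\tilde g_n(X)Dg_n(X)\big]\\
&\approx\E\big[\tilde b_x(\tilde\Psi_n^-)\,b_x(\Psi_n^+)\big]+\E\big[m(X)\,b_x(\Psi_n)\big].
\end{align*}

\smallskip
\textbf{Step 3}, the limit. We insert this into \eqref{qn}. By It\^o's isometry and \eqref{Idef},
\[
q_n'(0)=\E[\Psi_nI]+\int_{x_0}^{x_1}\E\big[\tilde b_x(\tilde\Psi_n^-)\,b_x(\Psi_n^+)\big]\,d\varrho(x)+O(M_n\epsilon_n).
\]
Only finitely many factorizations occur as $x$ varies. For each of them, $\tilde\Psi_n^-\to\Phi_x^-$ and $\Psi_n^+\to\Phi_x^+$ in $L^2$. By \eqref{ito} and its backward analogue, we may let $n\to\infty$. Outside of $[x_0,x_1]$, one of $\Phi_x^\pm$ equals $1$, and so the integrand in \eqref{respformula} vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{ward}}

Let $F$ and $G$ be supported in $\{|s|,|r|\leq\ell\}$. We may assume that $T\geq2\ell$, since otherwise the left hand side is at most $C_{F,G}$. Put $L:=A^2T$. Fix a Lipschitz function $\chi:\R\to[0,1]$ which equals $1$ on $[-3,3]$ and vanishes outside of $[-4,4]$. Consider the wave packets
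\[
F_L:=\sum_{|n|\leq L}e^{-i\kappa n}U_{n\mathbf e}F,\qquad G_L:=\sum_n\chi(n/L)e^{-i\kappa n}U_{n\mathbf e}G_h.
\]
Then $\bar F_LG_L$ is a superposition of constants and of products covered by Proposition~\ref{response}. Writing $\Rem(Y):=\delta(Y)-\E[YI]$, we estimate the three terms in
\begin{equation}\label{threeterms}
\delta(\bar F_LG_L)=\E[\bar F_LG_LI]+\Rem(\bar F_LG_L).
\end{equation}
Constants in $O(\cdot)$ may depend on both $F$ and $G$.

\smallskip
\textbf{Step 1}, the response. A change of variables shows that $F(u^\theta)$ is differentiable in $\theta$, in $L^\infty(\PP)$. Its derivative $\Lambda F$ at $\theta=0$ belongs to $\cO$, up to a constant. By \eqref{scaling}, for $z=(s,r)$,
\[
\delta(\bar F\,U_zG)=\E\big[\bar F\,U_z\big(2r\partial_r-(p+1)s\partial_s\big)G\big]+\E\big[\overline{\Lambda F}\,U_zG\big]+\E\big[\bar F\,U_z\Lambda G\big].
\]
Take $z=z_{t,n}$ with $|t|\leq T$. For $|n|>2T$, all three terms are exponentially small in $|n|$, by Lemma~\ref{markov}. When summed against $e^{-i\kappa n}$, the last two terms are $O(1)$, by Proposition~\ref{fourier}. Since $u^\theta$ is stationary, $\delta$ is translation invariant. Finally, $\chi((n+n')/L)=1$ when $|n'|\leq L$ and $|n|\leq2L$. Therefore,
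\begin{equation}\label{step1}
\frac{\delta(\bar F_LG_L)}{2\lfloor L\rfloor+1}=\int\big(2\sR_t(F,G)-(p+1)\sS_t(F,G)\big)\,dh+O(1).
\end{equation}

\smallskip
\textbf{Step 2}, the main term. Let $\chi_L(\eta):=\sum_n\chi(n/L)e^{i\eta n}$, so that $\hat G_L(\kappa+\eta)=\chi_L(\eta)\hat G_h(\kappa+\eta)$. Parseval's identity gives
\[
\int_{-\pi}^\pi|\chi_L(\eta)|^2\,d\eta\lesssim L,\qquad\int_{-\pi}^\pi\eta^2|\chi_L(\eta)|^2\,d\eta\lesssim L^{-1},
\]
and Proposition~\ref{fourier} gives $\|\hat G_h(\kappa+\eta)-\hat G_h(\kappa)\|\lesssim|\eta|(T\|\hat G\|+C_G)$. Thus
\[
\|G_L\|_2\lesssim L^{1/2}\|\hat G_h\|+L^{-1/2}\big(T\|\hat G\|+C_G\big).
\]
We have $\|F_L\|_4\leq C_F\sqrt L$ by \eqref{fourth}, and $\|I\|_4\lesssim\sqrt{TL}$. As $L=A^2T$, H\"older's inequality yields
\begin{equation}\label{step2}
L^{-1}\big|\E[\bar F_LG_LI]\big|\leq C_FT\Big(A\|\hat G_h\|+A^{-1}\|\hat G\|\Big)+O(1).
\end{equation}

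\smallskip
\textbf{Step 3}, the remainder. We claim that
\begin{equation}\label{step3}
\Rem(\bar F_LG_L)=O(L^{3/2}).
\end{equation}
Recall that $\bar F$ and $G$ are superpositions of centered products. We fix one product from each, and a time $t$ in the support of $h$. We must bound a sum, with bounded coefficients, of terms $\Rem(\Phi_1^\circ\Phi_2^\circ)$, where each of $\Phi_1$ and $\Phi_2$ runs over $O(L)$ translates by multiples of $\mathbf e$. Our bound will be uniform in the choices made.

Let $J_i$ be the smallest interval containing the $s$-coordinates of the points of $\Phi_i$. There are $O(L)$ pairs for which $J_1$ meets $J_2$. Each contributes $O(1)$, by \eqref{respformula} and \eqref{ito}.

Suppose next that $J_1$ lies to the left of $J_2$. Let $\Sigma_i:=\{x\in\Sigma:s(x)\in J_i\}$. For $Y\in L^2(\PP)$, define
\begin{align*}
\lambda_1(Y)&:=\int_{\Sigma_1}\E\big[\tilde b_x(\Phi_{1,x}^-)\,b_x(\Phi_{1,x}^+Y)\big]\,d\varrho+\int_{\Sigma\setminus\Sigma_1}\E\big[\tilde b_x(\Phi_1)\,b_x(Y)\big]\,d\varrho,\\
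\lambda_2(Y)&:=\int_{\Sigma_2}\E\big[\tilde b_x(Y\Phi_{2,x}^-)\,b_x(\Phi_{2,x}^+)\big]\,d\varrho-\int_{\Sigma_2}\E\big[\tilde b_x(Y)\,b_x(\Phi_2)\big]\,d\varrho.
\end{align*}
The linear functional $\lambda_i$ depends only on $\Phi_i$. Its norm is $O(1)$, because $\Phi_i$ has a bounded number of bounded factors. Observe that $\tilde b_x(\Phi_1)=0$ when $s(x)$ is to the left of $J_1$, and that $b_x(\Phi_2)=0$ when $s(x)$ is to the right of $J_2$. So \eqref{respformula} gives $\Rem(\Phi_1\Phi_2)=\lambda_1(\Phi_2)+\lambda_2(\Phi_1)$ and $\Rem(\Phi_i)=\lambda_i(1)$. Since $\Rem(1)=0$, it follows that
\[
\Rem(\Phi_1^\circ\Phi_2^\circ)=\lambda_1(\Phi_2^\circ)+\lambda_2(\Phi_1^\circ).
\]
In the first term, we fix $\Phi_1$ and sum over $\Phi_2$ inside of $\lambda_1$. By \eqref{fourth}, the result is $O(\sqrt L)$. In the second term, we fix $\Phi_2$ and sum over $\Phi_1$. The total is $O(L^{3/2})$. The pairs with $J_2$ to the left of $J_1$ are treated by exchanging the indices. This proves \eqref{step3}.

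\smallskip
Since $\sqrt L=A\sqrt T$, the estimates \eqref{threeterms}--\eqref{step3} give the desired bound for the combination $2\sR_t-(p+1)\sS_t$. The reflection $x\mapsto-x$ exchanges $s$ with $r$, and $k$ with $-k$. By \eqref{parseval}, it preserves the norms on the right hand side. So the same bound holds for $2\sS_t-(p+1)\sR_t$. These two combinations are linearly independent, because $(p+1)^2\neq4$. \qed

\begin{rem}
The last line is where the nonlinearity is essential. For $p=1$, the map \eqref{scaling} is a boost followed by multiplication by a constant, and the two combinations agree up to sign. This is consistent with \eqref{KG}.
\end{rem}

\section{Decay of correlations}\label{secdecay}

In this section, we deduce Theorems~\ref{light} and~\ref{sparse} from Theorem~\ref{ward}.

\subsection{Proof of Theorem~\ref{light}}

By \eqref{Cform}, the reflection $x\mapsto-x$ identifies the spaces $\cH$ at $k$ and at $-k$, and commutes with time translation. So we may assume that $\omega=-k$. Then
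\[
\hat U_{(s,r)}\psi=e^{-2ikr}\psi.
\]
Let $S:=U_{(1,0)}$, so that $\hat S\psi=\psi$. We first show that $S\psi=\psi$ holds in $L^2(\PP)$ itself. We then use the equation to show that this forces $\psi=0$.

\smallskip
\textbf{Step 1}. Write $\Pi=\Pi_1+\Pi_2$, where $\Pi_1:=P_{(0,-1)}-P_0$ and $\Pi_2:=P_{\mathbf e}-P_{(0,-1)}$. The operator $S$ maps the range of $\Pi_1$ into $\cK$, and the range of $\Pi_2$ into $U_{\mathbf e}\cK$. By \eqref{Uhat},
\begin{equation}\label{Shat}
\hat S(\kappa)=S\Pi_1+e^{i\kappa}U_{-\mathbf e}S\Pi_2,\qquad\text{and so}\qquad i\partial_\kappa\hat S=-\hat S\Pi_2.
\end{equation}
Let $F,G\in\cO$, and let $T$ be a positive even integer. We move $\partial_r$ onto $F$, and shift the index of summation by $T/2$. This gives
\begin{align*}
e^{ikT}\sR_T(F,G)&=\sum_nne^{-i\kappa n}\,\E\big[\overline{\partial_rF}\,U_{n\mathbf e}S^TG\big]=i\partial_\kappa\big\langle\partial_r\hat F,\hat S^T\hat G\big\rangle\\
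&=-\sum_{j=0}^{T-1}\big\langle\partial_r\hat F,\hat S^{T-j}\Pi_2\hat S^j\hat G\big\rangle+O(1).
\end{align*}
Replacing $\hat G$ by $\psi$ in the last sum costs at most $C_FT\|\hat G-\psi\|$. By the mean ergodic theorem, $\frac1T\sum_{j=1}^T\hat S^j\Pi_2\psi$ converges to the projection $\xi$ of $\Pi_2\psi$ onto $\ker(\hat S-1)$.

We apply Theorem~\ref{ward} with the measure $h$ that has mass $1$ at $T$ and mass $-e^{-ikT}$ at $0$. Then $\|\hat G_h\|\leq2\|\hat G-\psi\|$. Dividing by $T$ and letting $T\to\infty$, we obtain
\[
|\langle\partial_r\hat F,\xi\rangle|\leq C_F\Big(A\|\hat G-\psi\|+A^{-1}\|\hat G\|\Big).
\]
Now let $\hat G\to\psi$, and then let $A\to\infty$. We find that $\langle\partial_r\hat F,\xi\rangle=0$ for all $F\in\cO$. Hence $\langle\hat U_{(0,r)}\hat F,\xi\rangle$ does not depend on $r$. Letting $\hat F\to\psi$, neither does $e^{2ikr}\langle\psi,\xi\rangle$. As $k\neq0$,
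\[
0=\langle\psi,\xi\rangle=\langle\psi,\Pi_2\psi\rangle=\|\Pi_2\psi\|^2.
\]
Thus $\psi=\Pi_1\psi$ and, by \eqref{Shat}, $S\psi=\psi$.

\smallskip
\textbf{Step 2}. For $0\leq\rho\leq1$, let $y_\rho:=u(0,-\rho)$ and $N_\rho:=P_{(0,-\rho)}\psi$. Then $N_0=0$ and $N_1=\psi$. By \eqref{ito}, we have $dN_\rho=b_\rho\,dB_\rho$, where $B$ is the Brownian motion driving $y$. The function $P_{(1,-\rho)}\psi=SN_\rho$ has the same norm as its projection $N_\rho$. Consequently,
\begin{equation}\label{frozen}
P_{(\sigma,-\rho)}\psi=N_\rho\qquad\text{for }0\leq\sigma\leq1.
\end{equation}

Let $0\leq\rho_1<\rho_2\leq1$, let $H\in L^\infty(\cF_{(0,-\rho_1)})$, and put $Y:=H(N_{\rho_2}-N_{\rho_1})$. Then $Y$ is $\cF_{(0,-\rho_2)}$-measurable, and $P_{(\sigma,-\rho_1)}Y=0$ by \eqref{frozen}. We multiply \eqref{rect}, on the rectangle $[0,\sigma]\times[-\rho_2,-\rho_1]$, by $Y$ and take expectations. The two corners on $r=-\rho_1$ drop out, leaving
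\[
\E\big[Y\big(u(\sigma,-\rho_2)-u(0,-\rho_2)\big)\big]=\E\left[Y\int_0^\sigma\!\int_{\rho_1}^{\rho_2}V'(u(s,-\rho))\,d\rho\,ds\right].
\]
Divide by $\sigma$ and let $\sigma\downarrow0$. By Lemma~\ref{markov}, the left hand side tends to $\E[Ya(y_{\rho_2})]$. Also, $\E[Ya(y_{\rho_1})]=0$. By It\^o's formula and \eqref{riccati},
\[
0=\E\left[Y\Big(a(y_{\rho_2})-a(y_{\rho_1})-\int_{\rho_1}^{\rho_2}V'(y_\rho)\,d\rho\Big)\right]=\E\left[H\int_{\rho_1}^{\rho_2}a'(y_\rho)b_\rho\,d\rho\right].
\]
So $\int_0^\rho a'(y)b$ is a continuous martingale of finite variation, and must vanish. Since $a'<0$ everywhere (cf., Lemma~\ref{ground}), we conclude that $b=0$ and $\psi=0$. \qed

\subsection{Proof of Theorem~\ref{sparse}}

Since $t=s+r$, we have, for $H\in\cO$,
\[
t\langle\hat H,\hat\tau_t\Box\hat G\rangle=-\sS_t(\partial_rH,G)-\sR_t(\partial_sH,G).
\]
We take $H=\Box G$. For $A$, $T$, and $h$ as in Theorem~\ref{ward}, it follows that
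\begin{equation}\label{boxward}
\left|\int t\,\langle\Box\hat G,\hat\tau_t\Box\hat G\rangle\,dh(t)\right|\lesssim_GT\Big(A\|\hat G_h\|+A^{-1}+AT^{-1/2}\Big).
\end{equation}

We may assume that $\|\hat G\|\leq1$. Let $E:=\{t\in\R:|\langle\Box\hat F,\hat\tau_t\hat G\rangle|>\varepsilon\}$. For $t\in E$, let $v_t$ be the unimodular multiple of $\hat\tau_t\hat G$ for which $\langle\Box\hat F,v_t\rangle>\varepsilon$. For an interval $J$ which meets $E$, let $\mathcal C(J)$ be the closed convex hull of $\{v_t:t\in E\cap J\}$.

\begin{lem}\label{separate}
There exist an integer $M\geq1$ and $\eta>0$ with the following property. Let $J_1,J_2$ be intervals of length $\ell\geq1$ which meet $E$, and whose centers are at distance $d\geq M\ell$. Then the distance between $\mathcal C(J_1)$ and $\mathcal C(J_2)$ is at least $\eta$.
\end{lem}

\begin{proof}
Say $J_1$ lies to the left of $J_2$. Let $w_i$ be a finite convex combination of the $v_t$, $t\in E\cap J_i$. Then $w_i=\hat G_{h_i}$, where $h_i$ is a measure on $J_i$ of total variation at most $1$. As $\Box$ is symmetric, $\langle\hat F,\Box w_1\rangle>\varepsilon$. Thus $\|\Box w_1\|\gtrsim\varepsilon$.

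Let $h$ be the image of $\bar h_1\otimes(h_2-h_1)$ under $(t,t')\mapsto t'-t$. It is supported in $[-2d,2d]$, has total variation at most $2$, and obeys $\|\hat G_h\|\leq\|w_2-w_1\|$. Furthermore,
\begin{align*}
\int t\,\langle\Box\hat G,\hat\tau_t\Box\hat G\rangle\,dh(t)&=d\,\langle\Box w_1,\Box w_2\rangle+O(\ell)\\
&=d\,\|\Box w_1\|^2+d\,\langle\Box^2w_1,w_2-w_1\rangle+O(\ell).
\end{align*}
Since $\|\Box^2w_1\|\leq\|\Box^2\hat G\|$, the estimate \eqref{boxward} with $T=2d$ gives
\[
\varepsilon^2\lesssim_{F,G}A\|w_2-w_1\|+A^{-1}+AM^{-1/2}.
\]
We choose $A$ large, and then $M$ large.
\end{proof}

Let $v_J$ be the element of least norm in $\mathcal C(J)$, and let $\nu(J):=\|v_J\|^2\in[0,1]$. If $J'\subseteq J$ also meets $E$, then $v_{J'}\in\mathcal C(J)$, and so
\begin{equation}\label{increment}
\|v_{J'}-v_J\|^2\leq\nu(J')-\nu(J).
\end{equation}

Put $N:=2(M+1)$. Suppose that $|J|\geq N$, and cut $J$ into $N$ pieces of equal length $\ell\geq1$. Call a piece $J'$ \textit{low} if it meets $E$ and $\nu(J')<\nu(J)+\eta^2/4$. By \eqref{increment}, any two low pieces obey $\|v_{J'}-v_{J''}\|<\eta$. By Lemma~\ref{separate}, their centers are then at distance less than $M\ell$. So all of the low pieces lie in one subinterval of $J$ of length $|J|/2$. On this subinterval, $\nu$ is at least $\nu(J)$.

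For integers $i,j\geq0$, let $e_j(i)$ be the supremum of $|E\cap J|$ over the intervals $J$ which meet $E$ and obey $|J|\leq2^iN$ and $\nu(J)>1-j\eta^2/4$. We set $e_j(i):=0$ if there are none. Then $e_0(i)=0$ and $e_j(0)\leq N$. The previous paragraph shows that
\[
e_j(i)\leq\max\big\{N,\ e_j(i-1)+Ne_{j-1}(i-1)\big\}.
\]
By induction, $e_j(i)\leq N(1+Ni)^j$. For $j>4/\eta^2$, the condition on $\nu(J)$ always holds. Taking $i=\lceil\log_2T\rceil$ finishes the proof. \qed

\appendix

\section{Some Facts About the Ground State}\label{appground}

The ground state $\Omega$ is even, and both $\Omega$ and $\Omega'$ decay at least exponentially. The eigenvalue equation and its derivative read
\begin{equation}\label{riccati}
a'+a^2=2(V-\lambda_0),\qquad\tfrac12a''+aa'=V'.
\end{equation}

\begin{lem}\label{ground}
We have $a'<0$ on $\R$, and $\Omega(y)\leq C\exp(-c|y|^{(p+3)/2})$. The function $a$ and its first three derivatives grow at most polynomially.
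\end{lem}

\begin{proof}
By \eqref{riccati}, $(a'\Omega^2)'=2V'\Omega^2$. As $a'\Omega^2=\Omega\Omega''-(\Omega')^2$ vanishes at infinity,
\begin{equation}\label{aprime}
a'(y)=-\frac2{\Omega(y)^2}\int_y^\infty V'(w)\Omega(w)^2\,dw.
\end{equation}
This is negative for $y\geq0$, and $a'$ is even. Thus $a(y)<0$ and $a(y)^2>2(V(y)-\lambda_0)$ for $y>0$, which gives the bound on $\Omega$. For $w\geq y\geq1$, we have $\Omega(w)\leq\Omega(y)e^{a(1)(w-y)}$. So \eqref{aprime} gives $|a'(y)|\lesssim(1+|y|)^p$. The other bounds follow from \eqref{riccati}.
\end{proof}

\section{Varying the Coefficients of a Diffusion}

In this section, we prove the sensitivity formula used in \eqref{qn}. Formulas of this type are familiar from the functional It\^o calculus of \cite{Dup}.

Let $Z\subseteq[x_0,x_1]$ be finite, and let $\zeta_x$ be constant between consecutive points of $Z$. Let $y^\theta$ be the diffusion with generator \eqref{generator} and initial density $e^\theta\Omega(e^\theta y)^2$, and let $y=y^0$. Let $y^{x,c}$ be the path which agrees with $y$ before $x$, and which then solves \eqref{sde} starting from $y_x+c$, with the same Brownian motion. For a functional $\Psi$ on paths, let
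\[
\nabla_x^j\Psi:=\frac{d^j}{dc^j}\Big|_{c=0}\E\big[\Psi(y^{x,c})\ \big|\ y|_{[x_0,x]}\big].
\]

\begin{lem}\label{vega}
Let $\Psi$ be a bounded functional on right-continuous paths with left limits, having three bounded, continuous Fr\'echet derivatives in the supremum norm. Suppose that
\begin{equation}\label{thin}
|\Psi(w)-\Psi(\tilde w)|\lesssim\sigma\|w-\tilde w\|_\infty
\end{equation}
whenever $w=\tilde w$ outside of a closed interval of length $\sigma$ which avoids $Z$. Then $q(\theta):=\E\Psi(y^\theta)$ obeys $|q''(\theta)|\lesssim\|\Psi\|_{C^2}$ for $|\theta|\leq1$, and
\[
q'(0)=\E\big[\Psi(y)\big(1+2y_{x_0}a(y_{x_0})\big)\big]+\int_{x_0}^{x_1}\E\Big[c_x\nabla_x\Psi+\tfrac{\zeta_x-2}2\nabla_x^2\Psi\Big]\,dx,
\]
where $c_x=(\zeta_x-1)a(y_x)+y_xa'(y_x)$. Moreover, $\nabla_x\Psi$ is the integrand in the martingale representation of $\Psi(y)$.
\end{lem}

\begin{proof}
We realize $y^\theta=e^{-\theta}Y^\theta$, where
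\[
dY_x^\theta=e^{\zeta_x\theta}a(Y_x^\theta)\,dx+e^{\zeta_x\theta/2}\,dB_x,
\]
and where $Y_{x_0}^\theta$ has density $\Omega^2$ and does not depend on $\theta$. The first two derivatives of $Y^\theta$ in $\theta$ solve linear equations with the negative coefficient $e^{\zeta_x\theta}a'(Y^\theta)$. By Lemma~\ref{ground}, their suprema have moments of all orders. This gives the bound on $q''$. Similarly, the first three derivatives of $y^{x,c}$ in $c$ have conditional moments which are polynomially bounded in $|y_x+c|$. The first of these, at $c=0$, is the Malliavin derivative of $y$ at $x$. So the last assertion is the Clark--Ocone formula (cf., \cite{Nua}).

Fix $\theta$. Consider the path which follows $y^\theta$ up to $x$, and which solves \eqref{sde} afterwards. Let $\Upsilon(x)$ be the expectation of $\Psi$ on this path; it is continuous in $x$. Suppose that $[x,x+\sigma]$ avoids $Z$. In both $\Upsilon(x)$ and $\Upsilon(x+\sigma)$, we freeze the path on $[x,x+\sigma)$, so that its increment becomes a jump at $x+\sigma$. By \eqref{thin}, this costs $O(\sigma^{3/2})$. The two expectations now differ only in the law of this jump. We expand to second order in the size of the jump, with an error $O(\sigma^{3/2})$, and let $\sigma\downarrow0$. This gives
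\[
\Upsilon'(x)=\E\Big[\big(e^{(\zeta_x-1)\theta}a(e^\theta y_x^\theta)-a(y_x^\theta)\big)\nabla_x\Psi+\tfrac12\big(e^{(\zeta_x-2)\theta}-1\big)\nabla_x^2\Psi\Big],
\]
where $\nabla_x^j\Psi$ is evaluated on $y^\theta|_{[x_0,x]}$. Finally,
\[
\Upsilon(x_1)=q(\theta),\qquad\Upsilon(x_0)=\E\left[\Psi(y)\,\frac{e^\theta\Omega(e^\theta y_{x_0})^2}{\Omega(y_{x_0})^2}\right].
\]
We integrate in $x$, subtract $q(0)$, divide by $\theta$, and let $\theta\to0$.
\end{proof}

\end{document}
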